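# Dospinescu's infinitesimal formula in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a two-dimensional absolutely irreducible representation $V$ of $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$, Dospinescu computed the action of $\mathfrak{gl}_2$ on $D_{\rm rig}(V)$. His theorem is equivalent to an identity relating Colmez's involution, multiplication by $t$, and the Sen polynomial. We extend this identity to all representations of all dimensions. The main step proves, in every rank, Nakamura's conjecture that Colmez's convolution trivializes the determinant of Iwasawa cohomology over the Iwasawa algebra.

## 1. Introduction

### Notation

Let $p$ be any prime and $L/\mathbf Q_p$ a finite extension with integers $\mathcal O$. Put $y=1+T$ and $t=\log y$. Let $\mathcal R$ be the Robba ring over $L$, and $\mathcal O^\dagger$ its subring of series with coefficients in $\mathcal O$.

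Write $\Gamma=\{\sigma_a:a\in\mathbf Z_p^\times\}=\mu\times\gamma_*^{\mathbf Z_p}$, with $\mu$ finite, and put $X=\gamma_*-1$. Replacing $T$ by $X$ in $\mathcal O^\dagger[\mu]\subset\mathcal R[\mu]$ gives rings $\Omega^\dagger\subset\mathcal R(\Gamma)$. For $n\ge2$ put $\gamma_n=\sigma_{1+p^n}$ and $X_n=\gamma_n-1$, and let $\mathcal R(\Gamma_n)\subset\mathcal R(\Gamma)$ be the Robba ring in $X_n$. Set
$$\nabla=\frac{\log\gamma_n}{\log(1+p^n)},\qquad \mathrm{Tw}(\sigma_a)=a^{-1}\sigma_a .$$
The map $\mathrm{Tw}$ extends to a continuous automorphism of these rings.

For an $L$-representation $V$ of $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$, put $\Delta=D_{\rm rig}(V)$. Let $P_V$ be the Sen polynomial, normalized so that $\mathbf Q_p(1)$ has weight $1$.

### Previous results

For $V$ absolutely irreducible of dimension two, Dospinescu [D, Thm. 1.1] proved that $u^-\in\mathfrak{gl}_2$ acts on $\Delta$ by $-t^{-1}P_V(\nabla)$. As he notes, this is equivalent to the identity [D, Cor. 1.3]
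$$w_D(tx)=-t^{-1}P_V(\nabla)\,w_D(x)\qquad(x\in\Delta^{\psi=0}),\tag{1}$$
where $w_D$ is Colmez's involution. Even the existence of $w_D$ on $\Delta^{\psi=0}$ comes from the $p$-adic Langlands correspondence, by analytic continuation from the crystalline case [C2, §V.2].

Colmez [C3] extended the theory to non-étale modules of rank two. Dospinescu, Paškūnas and Schraen [DPS] computed infinitesimal characters from Sen operators for completed cohomology and patched modules of more general groups. Their results concern Banach representations and give no analogue of (1) on a $(\varphi,\Gamma)$-module of higher rank. The $\mathrm{GL}_2$ method does not reach absolutely irreducible $V$ of dimension at least three, since these do not occur in the correspondence [CDP].

Nakamura [N2, §2.3] proposed a construction of Kato's local $\varepsilon$-isomorphism in every rank, using Colmez's convolution [C1, §V.4]. He conjectured that it gives an isomorphism of determinants, and that this isomorphism descends to the Iwasawa algebra. In rank two he proved the first assertion, and almost all cases of the second, using the $p$-adic Langlands correspondence; see also [RJ]. In higher rank, $\varepsilon$-isomorphisms were known for twists of crystalline representations [BB, LVZ] and, without integrality, for trianguline families [N1]. The introduction of [IN] surveys these results.

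### New results

Let $(A,\mathfrak m)$ be a complete noetherian local $\mathbf Z_p$-algebra with finite residue field. Put
$$\Lambda=A[[\Gamma]],\qquad \Omega=\varprojlim_k\,(A/\mathfrak m^k)[\mu]((X)).$$
Let $D$ be the étale $(\varphi,\Gamma)$-module of a free $A$-representation of rank $d$, and put $M=D^{\psi=0}$. Choose a basis $e$ of $\det D$ with $\varphi e=\alpha e$ and $\sigma_ae=\delta(a)e$, where $\alpha,\delta(a)\in A^\times$. Put $\mathrm{res}(fe)=\mathrm{Res}_{T=0}(f\,dT/y)$.

Let $\iota_n(z)=y\varphi^n(z)$. Then $M=\bigoplus_a\sigma_a\iota_n(D)$, where $a$ runs through representatives of $(\mathbf Z/p^n)^\times$. For $x_j=\sum_a\sigma_a\iota_n(x_{j,a})\in M$, the convolution determinant of Colmez and Nakamura is
$$\langle x_1,\dots,x_d\rangle=\lim_n S_n,\qquad S_n=\sum_{a_1,\dots,a_d}\sigma_{a_1\cdots a_d}\,\iota_n(x_{1,a_1}\wedge\dots\wedge x_{d,a_d}).\tag{2}$$
It lies in $(\det D)^{\psi=0}$, which is free over $\Omega$ on $ye$. Define $\{x_1,\dots,x_d\}\in\Omega$ by
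$$\langle x_1,\dots,x_d\rangle=\{x_1,\dots,x_d\}\cdot ye .$$

**Theorem A.** *Let $V$ be any $L$-representation, of any dimension $d\geq 1$, and let $D$ be the module of a stable $\mathcal O$-lattice.*

1. *The form $\{\ \}$ sends $(D^{\dagger,\psi=0})^d$ into $\Omega^\dagger$. It extends to an isomorphism $\bigwedge^d_{\mathcal R(\Gamma)}\Delta^{\psi=0}\simeq\mathcal R(\Gamma)$.*

2. *For all $x_j\in\Delta^{\psi=0}$,*
$$\boxed{\{tx_1,\dots,tx_d\}=P_V(\nabla)\cdot\mathrm{Tw}\{x_1,\dots,x_d\}.}\tag{3}$$

3. *For $d\ge2$ there is a unique map $w:(\Delta^{\psi=0})^{d-1}\to(\bigwedge^{d-1}_{\mathcal R}\Delta)^{\psi=0}$ such that*
$$\mathrm{res}\big(\sigma_{-1}w(x_1,\dots,x_{d-1})\wedge x_d\big)=\mathrm{res}\big(y^{-1}\langle x_1,\dots,x_d\rangle\big)$$
*for all $x_j\in\Delta^{\psi=0}$. It satisfies*
$$w(tx_1,\dots,tx_{d-1})=(-1)^{d-1}\,t^{-1}P_{\wedge^{d-1}V}(\nabla)\,w(x_1,\dots,x_{d-1}).\tag{4}$$
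*For $d=2$ we have $w=w_D$, and (4) is Dospinescu's identity (1).*

The proof uses neither the $p$-adic Langlands correspondence nor density of crystalline points. In particular it gives a direct proof that $w_D$ preserves overconvergence.

Let $K=[D\xrightarrow{1-\psi}D]$, in degrees $0,1$. The projection $1-\varphi\psi:K\to M$ identifies $\det_\Lambda K$ with a free rank-one $\Lambda$-submodule of $\bigwedge^d_\Omega M$ (see §4).

**Theorem B.** *For every $A$ and $D$, the form $\{\ \}$ is an isomorphism $\bigwedge^d_\Omega M\simeq\Omega$ which carries $\det_\Lambda K$ onto $\Lambda$. It is compatible with base change and short exact sequences.*

Applied to $D$ and $\det D$, this proves the isomorphism and descent assertions of Nakamura's conjecture in every rank. I do not prove Kato's further prediction, the interpolation formula at all de Rham points.

Finally, (3) has an intrinsic version without étaleness. Call an isomorphism $\bigwedge^d_{\mathcal R(\Gamma)}\Delta^{\psi=0}\simeq\mathcal R(\Gamma)$ *local* if it sends $(\iota_n\Delta)^d$ into $\mathcal R(\Gamma_n)$ for all large $n$.

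**Theorem C.** *Let $\Delta$ be any $(\varphi,\Gamma)$-module of rank $d$ over $\mathcal R$. After a finite extension of $L$, a local isomorphism exists. It is unique up to $L^\times$ and satisfies (3) with the Sen polynomial of $\Delta$.*

To prove Theorem B, we express the polar part of a logarithmic derivative through regularized traces. These traces vanish, ultimately because $\psi(1/T)=1/T$. The trace formalism is Tate's [T]; its use here was suggested by the de Rham $\varepsilon$-factors of [BBE]. Formula (3) then follows by comparing zeros and boundary growth.

### Standard inputs

* **(F1)** The complex $K$ computes Iwasawa cohomology up to a shift. It is perfect over $\Lambda$ and commutes with derived base change in $A$ [CC2; N2, §2.2].
* **(F2)** For $A=\mathcal O$, both $D$ and $\Delta$ arise from a free $\mathcal O^\dagger$-module $D^\dagger$. In a basis of $D^\dagger$, the matrices of $\Gamma$ converge on a common annulus and vary continuously there [CC1]. Moreover $D^{\psi=1}\subset D^\dagger$ [CC2, §III.3].
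* **(F3)** The $\Gamma$-actions extend to compatible continuous actions of $\Omega$, $\Omega^\dagger$, $\mathcal R(\Gamma)$ on $M$, $D^{\dagger,\psi=0}$, $\Delta^{\psi=0}$ [C2, §V.1; KPX, §3.1]. The residue pairing identifies $\mathcal R$ with its continuous dual [KPX, §2.1].
* **(F4)** Put $L_s=L\otimes\mathbf Q_p(\zeta_{p^s})$. For $s\ge n\gg0$, the fibre $D_{{\rm Sen},s}$ of $\Delta$ at $T=\zeta_{p^s}-1$ is $\Gamma$-isomorphic to $L_s\otimes_{L_n}D_{{\rm Sen},n}$. On $D_{{\rm Sen},n}$, the element $\gamma_n$ acts by $(1+p^n)^\Theta$, where $\Theta$ is $L_n$-linear with characteristic polynomial $P_V$ (Sen theory; see [D, §2]).
* **(F5)** Framed deformation rings of mod $p$ representations of $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ are $p$-torsion-free [BIP, Thm. 1.1]. We use this only for Theorem B when $A$ has $p$-torsion.

## 2. The convolution determinant

Suppose first that $A$ is finite, so that $D$ is free over $A((T))$. Choose a basis with $e_1\wedge\dots\wedge e_d=e$, and let $v(z)$ be the least $T$-order of a coordinate of $z$. There is $c\ge1$ such that, for all $a$ and $z$,
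$$v(\sigma_az)\ge v(z)-c,\qquad v(\varphi z)\ge pv(z)-c,\qquad v(\psi z)\ge v(z)/p-c.\tag{5}$$
The first bound follows from compactness of $\Gamma$. The element $\varphi(T)/T^p-1$ is nilpotent, so the elements $\varphi(T)^i/T^{pi}$, $i\in\mathbf Z$, have bounded poles. This gives the second bound, and the third follows using $\psi(\varphi(T)^iz)=T^i\psi(z)$.

We have $X_n\iota_n=\iota_nG_n$, where
$$G_n=y\gamma_n-1=T+y(\gamma_n-1).$$
The next lemma is the perturbation argument of [C2, §V.1].

**Lemma 2.1.** *For large $n$, the operator $G_n$ is invertible and*
$$J_n\Big(\sum f_j(T)e_j\Big)=\sum f_j(G_n)e_j$$
*is a bijection of $D$ preserving $v$. Hence $x^{(n)}=(\iota_ne_1,\dots,\iota_ne_d)$ is an $\Omega$-basis of $M$.*

*Proof.* We have $\gamma_ne_j\to e_j$ and $\gamma_n(T)/T\to1$. So for large $n$ the operator $\gamma_n-1$ raises $v$ by at least $2$. Then $G_n^i=T^i(1+\epsilon_i)$ for every $i\in\mathbf Z$, with $\epsilon_i$ raising $v$ by at least $1$. Thus $J_n-1$ raises $v$ by at least $1$. The last assertion follows from $\Omega=\bigoplus_a\sigma_aA((X_n))$. ∎

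A locally constant function $f:\mathbf Z_p^\times\to A$ defines an operator $m_f$ on $M$, equal to $f(a)$ on $\sigma_a\iota_n(D)$ for large $n$. Let $m_{1/a}$ be the operator attached to $a\mapsto a^{-1}$. Let $\lambda:\Gamma\to\mathbf Z_p$ be the homomorphism with $\lambda(\gamma_*)=1$. Put $\ell=m_\lambda$ and $\theta=(1+X)\,d/dX$. Checking on group elements gives
$$m_{1/a}(fx)=\mathrm{Tw}(f)\,m_{1/a}x,\qquad \ell(fx)=\theta(f)x+f\ell x\qquad(f\in\Omega).$$

**Proposition 2.2.** *The limit (2) exists and is independent of the representatives, which may be chosen separately for each $j$. It is alternating and $\Omega$-multilinear. Moreover:*

(a) *If all $x_j$ lie in $\iota_n(D)$, then $\{x_1,\dots,x_d\}$ is a Laurent series in $X_n$.*

(b) *For large $n$, we have $\alpha^{-n}\{x^{(n)}\}\in1+X_nA[[X_n]]$. In particular $\{\ \}:\bigwedge^d_\Omega M\to\Omega$ is an isomorphism.*

(c) *We have*
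$$\{m_{1/a}x_1,\dots,m_{1/a}x_d\}=\mathrm{Tw}\{x_1,\dots,x_d\},\qquad \sum_j\{x_1,\dots,\ell x_j,\dots,x_d\}=\theta\{x_1,\dots,x_d\}.$$

(d) *The form is compatible with base change and short exact sequences.*

*Proof.* By (5), every bounded subset of $D$ lies in a bounded set $\mathcal B$ stable under $\Gamma$, $\psi$ and all $y^b$, $b\in\mathbf Z_p$. Suppose all $x_{j,a}$ at level $n$ lie in $\mathcal B$. Let $S'$ be the sum at level $n'\in\{n,n+1\}$, with arbitrary representatives. We claim that
$$S'-S_n\in\varphi^n(T)^{s_n}A[[T]]\,e\tag{6}$$
for large $n$, where $s_n\to\infty$ is nondecreasing and depends only on $\mathcal B$.

The right side is $\Gamma$-stable, so by multilinearity we may assume $x_j=\iota_n(z_j)$ and $S_n=\iota_n(\bigwedge_j z_j)$. The new representatives have the form $g=1+p^nb$. Write correspondingly $z_j=\sum_by^b\varphi^{n'-n}(z_{j,b})$. The new components $\sigma_g^{-1}z_{j,b}$ again lie in $\mathcal B$. With $g_j=1+p^nb_j$ and $C=\prod_j g_j$, we have
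$$S_n=\sum_{b_1,\dots,b_d} y^{1+p^n\sum b_j}\varphi^{n'}\Big(\bigwedge_jz_{j,b_j}\Big),\qquad S'=\sum_{b_1,\dots,b_d} y^{C}\varphi^{n'}\Big(\bigwedge_j\sigma_{C/g_j}z_{j,b_j}\Big).$$
Now $C=1+p^n\sum b_j+p^{2n}\beta$ with $\beta\in\mathbf Z_p$, and
$$y^{p^{2n-n'}\beta}\bigwedge_j\sigma_{C/g_j}z_{j,b_j}-\bigwedge_jz_{j,b_j}$$
tends to zero uniformly as $n\to\infty$, because $\mathcal B$ is relatively compact. This proves (6).

So (2) converges uniformly on bounded sets, independently of representatives. Translating one system of representatives gives $\Gamma$-linearity in that variable. Continuity then gives $\Lambda$-linearity, hence linearity over $\Omega=\Lambda[1/X]$. Using the same representatives in all variables shows that the form is alternating.

Assertions (a) and (c), and base change, follow directly from the sums $S_n$ and the fact that $ye\in\iota_n(\det D)$ for every $n$.

For the tuple $x^{(n)}$ we have $S_n=\iota_n(e)$. Thus (6) gives $\langle x^{(n)}\rangle\in\iota_n(e+TA[[T]]e)$ for large $n$. Lemma 2.1 for $\det D$ now gives (b), since $\iota_n(e)=\alpha^nye$.

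For a short exact sequence, choose the basis $(e_j)$ adapted to it. By (b), the ratio of $\{\ \}$ to the product of the forms of the submodule and quotient lies in $1+X_n\Lambda$ for all large $n$. It is therefore $1$. ∎

For general $A$, pass to the limit over the rings $A/\mathfrak m^k$. By Nakayama's lemma, $M$ is free over $\Omega$ on $x^{(n)}$ for large $n$, and $\{\ \}$ is an isomorphism. Assertions (a), (c) and (d) persist.

## 3. Regularized traces

In this section $A$ is finite. A *Tate module* is a topological direct summand of some $A((T))^r$. All operators are continuous and $A$-linear. Let $I^+$ be the ideal of operators with relatively compact image, $I^-$ the ideal of operators with open kernel, and $I^0=I^+\cap I^-$.

An endomorphism $f\in I^0$ of $A((T))^r$ has finitely many nonzero diagonal entries in the monomial basis. Let $\mathrm{Tr}f$ be their sum. For $f\in I^0$ and any $g$, the sum $\sum f_{ij}g_{ji}$ has finitely many nonzero terms, so $\mathrm{Tr}(fg)=\mathrm{Tr}(gf)$. Thus the trace is independent of coordinates and extends to all Tate modules.

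A *cutoff* is an operator $\pi\in I^+$ with $1-\pi\in I^-$. Write $\pi^+=\pi$ and $\pi^-=1-\pi$. Modulo $I^0$, any two cutoffs agree, cutoffs commute with all operators, and $\pi^\pm$ acts as the identity on $I^\pm$.

Let $(W,\partial)$ be a bounded complex of Tate modules, with a chain automorphism $\gamma$ and a cutoff on each term. Brackets denote graded commutators, and $\mathrm{Str}$ is the alternating sum of traces. If there is $h\in I^\pm$ of degree $-1$ with $\pi^\pm-[\partial,h]\in I^0$, define
$$\chi^\pm(W)=\mathrm{Str}\big(\gamma(\pi^\pm-[\partial,h])\big).$$

**Lemma 3.1.**

(a) *The value $\chi^\pm(W)$ is independent of $h$. Replacing $\pi$ by $\pi'$ adds $\pm\mathrm{Str}(\gamma(\pi'-\pi))$.*

(b) *Suppose $W=W'\oplus W''$ as a graded module, compatibly with $\gamma$ and $\pi$, and $W'$ is a subcomplex. If $\chi^\pm$ is defined for $W'$ and for the quotient complex $W''$, then it is defined for $W$, and $\chi^\pm(W)=\chi^\pm(W')+\chi^\pm(W'')$.*

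(c) *If $W$ is exact, both invariants are defined and $\chi^+(W)+\chi^-(W)=0$. If also $[\partial,\pi]=0$, both vanish.*

*Proof.* (a) Let $h'$ be another choice. The maps $f=[\partial,h-h']\in I^0$ and $q=1-[\partial,h]\in I^\mp$ are chain maps, and
$$\gamma f=[\partial,\ h\gamma f+q\gamma(h-h')].$$
The second entry lies in $I^0$, so $\mathrm{Str}(\gamma f)=0$. The formula for a change of cutoff is immediate.

(b) Let $h_0$ be the direct sum of the two given homotopies, and put $\nu=\pi^\pm-[\partial,h_0]$. Then $\nu\in I^\pm$ is triangular with diagonal in $I^0$, so $\nu^2\in I^0$. Also $[\partial,\nu]\in I^0$. For $h=h_0(1+\nu)$ we obtain
$$[\partial,h]\equiv(\pi^\pm-\nu)(1+\nu)\equiv\pi^\pm\pmod{I^0}.$$
Since $h$ is triangular, the supertrace splits as claimed.

(c) A continuous surjection of Tate modules is open, by the open mapping theorem for locally compact groups. An open surjection onto $A((T))^r$ splits: lift the monomials so that the lifts tend to zero as the exponent tends to $+\infty$. The same then holds for summands. So $W$ has a continuous contraction $h_0$, and we may take $h=\pi^\pm h_0$. Both assertions follow. ∎

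The *standard cutoff* on $\Omega^r$ is the projection onto $\Lambda^r$ that deletes negative powers of $X$. It commutes with $\theta$. For $\gamma\in\Gamma$ and $\omega\in\Omega\,dX$, put
$$R_\gamma(\omega)=\mathrm{Tr}_{A[\mu]/A}\mathrm{Res}_{X=0}(\gamma\omega).$$
A check on monomials gives Tate's residue formula:
$$\mathrm{Tr}(\gamma f[\pi,g])=R_\gamma(\mathrm{tr}(f\,dg))\qquad(f,g\in M_r(\Omega)).\tag{7}$$

**Lemma 3.2.** *Let $W$ be a bounded exact complex of finite free $\Omega$-modules with chosen bases, and suppose its determinant in these bases is $\pm1$. Then $\chi^+(W)=0$ for the standard cutoffs and every $\gamma\in\Gamma$.*

*Proof.* The ring $\Omega$ is artinian. So in suitable bases $W$ is a sum of complexes $\Omega^r\xrightarrow{1}\Omega^r$, and in those bases $\chi^+=0$ by Lemma 3.1(c). A change of basis $g$ replaces $\pi$ by $g\pi g^{-1}$. By (7),
$$\mathrm{Tr}\big(\gamma(g\pi g^{-1}-\pi)\big)=-R_\gamma(d\log\det g).$$
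The alternating product of the determinants $\det g$ is $\pm1$, so these changes cancel. ∎

## 4. Proof of Theorem B

### Two vanishing results

Here $A$ is still finite, and $\gamma=\sigma_a$ with $a\ne1$.

**Lemma 4.1.** *If the same cutoff is used in both degrees, then*
$$\chi^+\big([D\xrightarrow{1-\varphi}D]\big)=0,\qquad \chi^-(K)=0.$$

*Proof.* By Lemma 3.1(a) we may choose the common cutoff freely. Fix an integer $s>4c$.

For the first complex, let $\pi$ retain the monomials $T^ie_j$ with $i\ge s$. By (5), $h=\sum_{r\ge0}\varphi^r\pi$ converges and lies in $I^+$. We have
$$(1-\varphi)h=\pi,\qquad \pi-h(1-\varphi)=h\varphi(1-\pi)\in I^0.$$
The operator $\gamma h\varphi(1-\pi)$ kills $T^ie_j$ when $i\ge s$. For $i<s$ it sends $T^ie_j$ to an element of order at least $\max(s,pi-c)-c>i$. All its diagonal entries therefore vanish.

For $K$, let $\pi$ retain the monomials with $i\ge-s$. By (5), $h=\sum_{r\ge0}(1-\pi)\psi^r$ is a pointwise finite sum and lies in $I^-$. We have
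$$h(1-\psi)=1-\pi,\qquad (1-\pi)-(1-\psi)h=\pi\psi h\in I^0.$$
The operator $\gamma\pi\psi h$ kills $T^ie_j$ when $i\ge-s$. For $i<-s$ it sends $T^ie_j$ to an element of order at least $i/p-2c>i$. Again the diagonal entries vanish. ∎

For an operator $f$ on $D$, put
$$f_{[n]}=\sum_{i=0}^{p^n-1}y^i\varphi^nf\psi^ny^{-i}.$$
Then $(f_{[1]})_{[n]}=f_{[n+1]}$. If $\pi$ is a cutoff, then $\pi_{[n]}$ is a cutoff preserving each summand $y^i\varphi^n(D)$.

**Proposition 4.2.** *For every cutoff $\pi$ on $D$ and every $n\ge v_p(a-1)$,*
$$\mathrm{Tr}\big(\gamma(\pi_{[n+1]}-\pi_{[n]})\big)=0.$$

*Proof.* Write $a-1=p^mb$ with $b\in\mathbf Z_p^\times$. Put $S=y^b-1$ and $f=\pi_{[1]}-\pi\in I^0$. The operator $\psi^ny^r\varphi^n$ equals $y^{r/p^n}$ if $p^n\mid r$, and is zero otherwise. Cyclicity of the trace gives
$$\mathrm{Tr}(\gamma f_{[n]})=\sum_{i=0}^{p^n-1}\mathrm{Tr}(\psi^ny^{(a-1)i}\varphi^n\gamma f)=\sum_{j=0}^{p^m-1}\mathrm{Tr}(y^{bj}\gamma f)=\mathrm{Tr}\Big(\frac{y^{a-1}-1}{S}\gamma f\Big).$$
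Put $U=S^{-1}\gamma$. Then $(y^{a-1}-1)S^{-1}\gamma=y^{-1}Uy-U$. So the last trace equals $\Phi(\pi_{[1]})-\Phi(\pi)$, where
$$\Phi(\pi)=\mathrm{Tr}\big(U(y\pi y^{-1}-\pi)\big).$$
The sum defining $\pi_{[1]}$ telescopes under conjugation by $y$:
$$y\pi_{[1]}y^{-1}-\pi_{[1]}=\varphi\,(y\pi y^{-1}-\pi)\,\psi .$$
Finally, $1/T=(1+y+\dots+y^{p-1})\varphi(1/T)$ gives $\psi(1/T)=1/T$. Applying $\sigma_b$ gives $\psi(1/S)=1/S$. Hence $\psi U\varphi=U$, and $\Phi(\pi_{[1]})=\Phi(\pi)$. ∎

### The determinant line

Now let $A$ be arbitrary. By (F1), choose a quasi-isomorphism $F\to K$ with $F$ a bounded complex of finite free $\Lambda$-modules. Put $F_\Omega=\Omega\otimes_\Lambda F$. Extending $F\to K\to M$ linearly gives a commutative square
$$\begin{matrix}F&\longrightarrow&F_\Omega\\ \downarrow&&\downarrow\\ K&\xrightarrow{\,1-\varphi\psi\,}&M.\end{matrix}\tag{8}$$

The decomposition $D=\varphi(D)\oplus M$ identifies $\mathrm{Cone}(K\to M)$ with a shift of $[D\xrightarrow{1-\varphi}D]$, because
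$$(1-\varphi\psi)-\varphi(1-\psi)=1-\varphi.$$
For finite $A$, the kernel of $1-\varphi$ is finite and its cokernel is discrete. Both are therefore $X$-power torsion, and $F_\Omega\to M$ is a quasi-isomorphism. Nakayama's lemma extends this to all $A$. This defines the inclusion $\det_\Lambda K\subset\bigwedge^d_\Omega M$.

Choose bases of the terms of $F$. Choose an $\Omega$-basis $x=(x_1,\dots,x_d)$ of $M$ whose wedge is the resulting generator of $\det_\Lambda K$. It remains to prove that
$$u=\{x_1,\dots,x_d\}\in\Omega^\times\quad\text{belongs to }\Lambda^\times.$$
By (F5) and base change, we may assume that $A$ is $p$-torsion-free.

In the basis $x$, write $\ell=\theta+N$ with $N\in M_d(\Omega)$. Proposition 2.2(c) gives
$$\theta u/u=\mathrm{tr}\,N.\tag{9}$$

### Vanishing of the polar part

Fix $\gamma=\sigma_a\ne1$ and reduce modulo $\mathfrak m^k$. Choose a cutoff $\pi$ on $D$. Take $n\ge v_p(a-1)$ so large that $\ell$ commutes with $\pi_{[n+1]}$ on $M$. In (8), use the identity cutoff on $F$, the standard cutoffs on $F_\Omega$, the cutoff $\pi_{[n]}$ on both terms of $K$, and $\pi_{[n+1]}$ on $M$.

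The cones of three sides of (8) have $\chi^+=0$:

* **The side $F\to F_\Omega$.** Its cone is a successive extension of shifts of complexes $[\Lambda^r\hookrightarrow\Omega^r]$. For each, take $h$ to be the standard projection.
* **The side $F\to K$.** We have $\chi^-(F)=0$ trivially and $\chi^-(K)=0$ by Lemma 4.1. So the cone has $\chi^-=0$. It is exact, so it also has $\chi^+=0$.
* **The side $K\to M$.** Its cone is a shift of $[D\xrightarrow{1-\varphi}D]$. The cutoff on the source is $\pi_{[n]}$. The cutoff on the target is $\varphi\pi_{[n]}\psi+\pi_{[n+1]}(1-\varphi\psi)=\pi_{[n+1]}$. Apply Lemma 4.1, Lemma 3.1(a) and Proposition 4.2.

Apply Lemma 3.1(b) to the total complex of (8), once by rows and once by columns. It follows that $\chi^+(\mathrm{Cone}(F_\Omega\to M))=0$.

Let $\pi_x$ be the standard cutoff on $M$ in the basis $x$. By Lemma 3.2, the same cone also has $\chi^+=0$ when $\pi_x$ is used on $M$. Thus the operator $f=\pi_x-\pi_{[n+1]}$ on $M$ satisfies $\mathrm{Tr}(\gamma f)=0$. Using (7) and $[\ell,\gamma]=\lambda(\gamma)\gamma$, we get
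$$R_\gamma(d\,\mathrm{tr}N)=\mathrm{Tr}(\gamma[\pi_x,\ell])=\mathrm{Tr}(\gamma[f,\ell])=\lambda(\gamma)\mathrm{Tr}(\gamma f)=0.$$
This holds for every $k$, hence over $A$.

Take $\gamma=\zeta\gamma_*^j$ with $\zeta\in\mu$ and $j\ge1$. Since $A$ is torsion-free, varying $\zeta$ gives
$$\mathrm{Res}\big((1+X)^j\,d\,\mathrm{tr}N\big)=0\quad\text{in }A[\mu].$$
The elements $(1+X)^j$, $j\geq1$, span a dense submodule of $A[[X]]$. So $d\,\mathrm{tr}N$ has no polar part. By torsion-freeness, neither does $\mathrm{tr}N$. By (9), $u'/u\in\Lambda$, where $u'=du/dX$.

Over each local factor $A'$ of $A[\mu]$, use the standard factorization of a unit:
$$u=X^ru_+u_-,\qquad u_+\in A'[[X]]^\times,\qquad u_-=1+\sum_{i>0}b_iX^{-i},$$
where the $b_i$ lie in the maximal ideal and tend to zero. The polar part of $u'/u$ is $r/X+u_-'/u_-$, and the second term involves only powers $X^{-i}$ with $i\ge2$. Torsion-freeness forces $r=0$ and $u_-=1$. Hence $u\in\Lambda^\times$. Together with Proposition 2.2, this proves Theorem B. ∎

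## 5. Proof of Theorem A(1) and A(2)

Now $A=\mathcal O$. Choose the $e_j$ to be a basis of $D^\dagger$. For $\rho<1$ put $|\sum a_iT^i|_\rho=\sup|a_i|\rho^i$. We use the same norm for series in $X_n$, and its maximum over coordinates on $\Delta$. For $f\in\mathcal O^\dagger$ we have $|f|_\rho\to\sup|a_i|$ as $\rho\to1$.

Let $\mathcal R_\rho$ be the ring of series converging on $|T|=\rho$, and put $\Delta_\rho=\bigoplus\mathcal R_\rho e_j$. Fix $\rho_0$ so that the annulus in (F2) contains $\rho_0\le|T|<1$.

**Lemma 5.1.** *For large $n$ and all $\rho\in[\rho_0,1)$, the operator $\gamma_n-1$ has norm at most $\rho^2$ on $\Delta_\rho$, and $J_n$ is a bijective isometry of $\Delta_\rho$. The tuple $x^{(n)}$ is a basis of $D^{\dagger,\psi=0}$ over $\Omega^\dagger$ and of $\Delta^{\psi=0}$ over $\mathcal R(\Gamma)$.*

*Proof.* Let $f$ be $\gamma_n(T)/T-1$ or an entry of $\mathrm{Mat}(\gamma_n)-1$. Its coefficients are integral, and $|f|_{\rho_0}\le\rho_0^2$ for large $n$. Considering each coefficient separately gives $|f|_\rho\le\rho^2$ throughout $[\rho_0,1)$. This proves the first assertion.

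As in Lemma 2.1, $J_n-1$ has norm at most $\rho$. So $J_n$ is a bijective isometry, with inverse $\sum_i(1-J_n)^i$. It is therefore bijective on $\Delta$ and on $D^\dagger=\{z\in\Delta:\limsup_{\rho\to1}|z|_\rho\le1\}$. ∎

The coordinates of $\iota_n(z)$ in the basis $x^{(n)}$ are those of $J_n^{-1}z$ in the basis $(e_j)$, with $T$ replaced by $X_n$. Fix a large $n$, write $x_j=\iota_n(e_j)$, and put $u=\{x^{(n)}\}\in\Omega^\times$.

### Overconvergence

Let $Q$ be the total ring of fractions of $\Lambda$. The rings $Q\subset\Omega^\dagger[1/p]\subset\Omega[1/p]$ are products of fields indexed by the characters of $\mu$. By §4, $Q\otimes K$ has cohomology only in degree zero, where it is free of rank $d$.

Choose a $Q$-basis $z_1,\dots,z_d$ of this cohomology in $D^{\psi=1}$. Theorem B gives
$$\{(1-\varphi)z_1,\dots,(1-\varphi)z_d\}\in Q^\times.$$
By (F2) and Lemma 5.1, this element equals $gu$ for some $g\in\Omega^\dagger$. Hence
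$$u\in\Omega^\dagger[1/p]^\times\cap\Omega^\times=(\Omega^\dagger)^\times.$$
This proves A(1). By Proposition 2.2(a), $u$ is a series in $X_n$. Since $n$ can be any large integer, the resulting isomorphism is local.

### Reduction of (3) to one determinant

Write $tx_j=\sum_iB_{ij}x_i$. Since $t\iota_n(z)=\iota_n(p^{-n}tz)$, the columns of $B$ are the coordinates of $J_n^{-1}(p^{-n}te_j)$. They converge on $\rho_0\le|X_n|<1$.

We have $t(fx)=\mathrm{Tw}(f)\,tx$ for $f\in\mathcal R(\Gamma)$. So (3) is equivalent to $H=P_V(\nabla)$, where
$$H=\det(B)\,u/\mathrm{Tw}(u)\in\mathcal R(\Gamma_n).$$

### Step 1: $P_V(\nabla)$ divides $H$

This step is a determinantal version of Dospinescu's Cayley–Hamilton argument. Let $\kappa_1,\dots,\kappa_d$ be the Sen weights, with multiplicity. As $n$ is large, the zeros of $P_V(\nabla)$ near the boundary, with multiplicity, are
$$X_n=\zeta(1+p^n)^{\kappa_i}-1,\tag{10}$$
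where $\zeta$ is a primitive $p^s$-th root of unity and $s$ is large. Fix such an $s$ and put $\rho=|\zeta_{p^s}-1|$. Then $\Delta_\rho/t\Delta_\rho=D_{{\rm Sen},s}$.

By (F4), $1+G_n$ acts on this quotient as the tensor product, over $L_n$, of $\zeta_{p^s}\gamma_n$ on $L_s$ and $(1+p^n)^\Theta$ on $D_{{\rm Sen},n}$. The $j$-th power of the first operator sends $1$ to $\zeta_{p^s}^{r(j)}$, where
$$r(j)=\frac{(1+p^n)^j-1}{p^n}.$$
The map $r$ is an isometry of $\mathbf Z_p$. Hence $1$ is a cyclic vector over $L_n$, and the characteristic polynomial of the first operator is $Z^{p^{s-n}}-\xi$, with $\xi$ a primitive $p^n$-th root of unity. Taking all $L$-algebra maps $L_n\to\overline L$, we find that the eigenvalues of $G_n$ on the $L$-vector space $D_{{\rm Sen},s}$ are exactly the numbers (10) for this $s$, with multiplicity.

Let the variable of the principal ideal domain $\mathcal R_\rho$ act on $\Delta_\rho$ through $G_n$. By Lemma 5.1 this module is free on the $e_j$. The closed subspace $t\Delta_\rho$ is stable under $T^{\pm1}$ and $\gamma_n$, so it is a submodule. It contains the columns of $B$. By elementary divisors, the characteristic polynomial of $G_n$ on the quotient divides $\det B$ in $\mathcal R_\rho$.

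This holds for all large $s$. Therefore $H/P_V(\nabla)\in\mathcal R(\Gamma_n)$.

### Step 2: $H$ is asymptotic to $\nabla^d$

For $z\in\Delta$ put $\|z\|=\limsup_{\rho\to1}|z|_\rho/|t|_\rho$. Lemma 5.1 and the logarithm series give $\|\nabla z\|\le p^n$ for $z\in D^\dagger$.

We also have $\|\varphi z\|\le p^{-1}\|z\|$. Indeed, for $\rho$ near $1$ we have $|\varphi f|_\rho=|f|_{\rho^p}$ and $|t|_{\rho^p}=p^{-1}|t|_\rho$, and the matrix of $\varphi$ has entries in $\mathcal O^\dagger$.

Fix $k\ge1$. Write $e_j=\sum_{i=0}^{p^k-1}y^i\varphi^k(z_{ij})$ with $z_{ij}\in D^\dagger$, and put
$$x_j'=\iota_n\Big(\sum_i\frac{y^i\varphi^k(z_{ij})}{1+p^ni}\Big).$$
Let $B_k$ be the matrix of $(x_j')$ in the basis $(x_j)$. Its entries are overconvergent series in $X_n$ with integral coefficients. Since $x_j'\equiv m_{1/a}x_j\pmod{p^k}$, Proposition 2.2(c) gives
$$\det(B_k)\,u\equiv\mathrm{Tw}(u)\pmod{p^k}.\tag{11}$$

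The Leibniz rule and $\nabla(y^b)=bty^b$ give
$$\nabla x_j'-tx_j=\iota_n(r_j),\qquad r_j=\sum_i\frac{y^i\varphi^k(\nabla z_{ij})}{1+p^ni}.$$
The estimates above show that $\|r_j\|\le p^{n-k}$. As a series in $X_n$, the element $\nabla$ has norm $|\nabla|_\rho=p^n|t|_\rho$. Since $J_n$ is an isometry,
$$\limsup_{\rho\to1}\frac{|B-\nabla B_k|_\rho}{|\nabla|_\rho}\le p^{-k}.$$
Taking determinants and using (11), we obtain
$$\limsup_{\rho\to1}\frac{|H-\nabla^d|_\rho}{|\nabla|_\rho^d}\le p^{-k}.$$
As $k$ is arbitrary, this limit is zero.

### Conclusion

The polynomial $P_V$ is monic of degree $d$, and $|\nabla|_\rho\to\infty$. By Steps 1 and 2, the Laurent series $H/P_V(\nabla)-1$ has $\rho$-norm tending to zero as $\rho\to1$. Each of its coefficients is therefore zero. This proves A(2). ∎

## 6. Proof of Theorem A(3)

For $\xi\in\bigwedge^{d-1}_{\mathcal R}\Delta$ and $x\in\Delta$, put $[\xi,x]=\mathrm{res}(\sigma_{-1}\xi\wedge x)$. We use the standard residue identities
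$$\mathrm{res}(\sigma_az)=a^{-1}\delta(a)\,\mathrm{res}(z),\qquad \mathrm{res}(\varphi z)=\alpha\,\mathrm{res}(z),\qquad \mathrm{res}(y^b\varphi^nz)=0\quad(p^n\nmid b).\tag{12}$$

By (F3) and (12), this pairing identifies $(\bigwedge^{d-1}\Delta)^{\psi=0}$ with the continuous dual of $\Delta^{\psi=0}$. The functional $x_d\mapsto\mathrm{res}(y^{-1}\langle x_1,\dots,x_d\rangle)$ is continuous by Lemma 5.1. So $w$ exists and is unique.

Put $\kappa=\sum\kappa_i$, the weight of $\delta$. From $\sigma_{-1}t=-t$ and the derivative of the first identity in (12), we get
$$[\xi,tx]=-[t\xi,x],\qquad[\xi,(\nabla+1)x]=[(\kappa-\nabla)\xi,x].$$

For $f\in\mathcal R(\Gamma)$ put $E(f)=\mathrm{res}(y^{-1}(f\cdot ye))$. The operator $y\,d/dT$ on $\mathcal Re$ sends $\mathrm{Tw}(f)\cdot ye$ to $f\cdot ye$. By integration by parts, it preserves the functional $z\mapsto\mathrm{res}(y^{-1}z)$. Hence $E\circ\mathrm{Tw}=E$.

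Write $\mathbf x=(x_1,\dots,x_{d-1})$. Since $\mathrm{Tw}(\nabla)=\nabla-1$, formula (3) gives
$$\begin{aligned}-[t\,w(t\mathbf x),x_d]&=E(\{t\mathbf x,tx_d\})=E\big(P_V(\nabla+1)\{\mathbf x,x_d\}\big)\\&=[w(\mathbf x),P_V(\nabla+1)x_d]=[P_V(\kappa-\nabla)w(\mathbf x),x_d].\end{aligned}$$
The weights of $\bigwedge^{d-1}V$ are the $\kappa-\kappa_i$, so $P_V(\kappa-\nabla)=(-1)^dP_{\wedge^{d-1}V}(\nabla)$. This proves (4).

### The case $d=2$

For $x=\sum_a\sigma_a\iota_n(x_a)\in M$, Colmez's formula for the involution (see [D, §3.1]) reads
$$w_D(x)=\lim_nW_n,\qquad W_n=\sum_aa^{-1}\delta(a)\,y^{1/a}\varphi^n(\sigma_{-1/a}x_a).$$
Expand $x'\in M$ using the representatives $1/a$. By (12),
$$[W_n,x']=\alpha^n\sum_a\mathrm{res}(x_a\wedge x'_{1/a})=\mathrm{res}\big(y^{-1}S_n(x,x')\big).$$
Thus $[w_Dx,x']=[wx,x']$ for $x,x'\in D^{\dagger,\psi=0}$. Both sides vanish for $x'\in\varphi(D^\dagger)$, so they agree for all $x'\in D^\dagger$.

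Testing against the elements $yT^ie_j$ shows that $\sigma_{-1}w_Dx\in D$ and $\sigma_{-1}wx\in\Delta$ have the same Laurent coefficients. So $w_Dx$ is overconvergent and equals $wx$. By continuity, $w$ is Colmez's extension of $w_D$ to $\Delta^{\psi=0}$. This completes the proof of Theorem A. ∎

To recover the Lie algebra statement of [D], note that $u^-=w_D\,t\,w_D$ on $\Delta^{\psi=0}$. By (1), the Casimir operator
$$2tu^-+2P_V(\nabla)+\tfrac12\big((\kappa_1-\kappa_2)^2-1\big)$$
acts there by the scalar $\frac12((\kappa_1-\kappa_2)^2-1)$. It commutes with $y$, and $\Delta=\Delta^{\psi=0}+y^{-1}\Delta^{\psi=0}$. So it acts by this scalar on all of $\Delta$, which gives [D, Thms. 1.1 and 1.2].

## 7. Proof of Theorem C

By Kedlaya's slope filtration theorem [Ke], $\Delta$ has a $(\varphi,\Gamma)$-stable filtration with free, pure graded pieces. After a finite extension of $L$, each piece becomes étale when $\varphi$ is multiplied by a suitable constant. It then comes from a Galois representation.

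Rescaling $\varphi$ changes neither the kernel of $\psi$, nor the images of the $\iota_n$, nor the Sen polynomial. So Theorem A gives a local isomorphism satisfying (3) for every graded piece.

The functors $\Delta\mapsto\Delta^{\psi=0}$ and $\Delta\mapsto\iota_n\Delta$ are exact. Multiplication by $t$ preserves the filtration, and Sen polynomials are multiplicative. Hence the tensor product of these isomorphisms is local and satisfies (3).

For large $n$, the module $\iota_n\Delta$ is free of rank $d$ over $\mathcal R(\Gamma_n)$, by Lemma 5.1 applied to the graded pieces. Two local isomorphisms therefore differ by an element $f\in\bigcap_n\mathcal R(\Gamma_n)^\times$. Units of a Robba ring are bounded, so after scaling $f$ has integral coefficients. If $\mathbf F$ is the residue field of $L$, the reduction of $f$ lies in $\bigcap_r\mathbf F((X^{p^r}))=\mathbf F$. Subtracting a constant, dividing by a uniformizer and repeating shows that $f$ is constant. ∎
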